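\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Triangular limits and staircases in rational surfaces]{Triangular limits of almost toric diagrams and infinite staircases in rational surfaces}
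\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a rational symplectic four-manifold with $c_1\cdot[\omega]>0$. Magill showed that a sequence of almost toric base diagrams converging nontrivially to a triangle gives a full filling of $M$ at its accumulation point, proved the converse for one-point blowups of $\CP^2$, and conjectured it in general. We prove this conjecture. We also show that an infinite staircase for $M$ never accumulates at a rational number, and that when $[\omega]$ is rational the only staircases are the six known monotone ones. As a consequence, a rational convex toric domain has an infinite staircase only if its polygon is a scaling of a reflexive polygon, as conjectured by Cristofaro-Gardiner, Holm, Mandini, and Pires.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ is a closed symplectic four-manifold that is \textbf{rational}, meaning diffeomorphic to $\CP^2$, a blowup of $\CP^2$, or $S^2\times S^2$. We put $\vol=[\omega]^2$ and $\per=c_1\cdot[\omega]$, and we assume $\per>0$. These are exactly the manifolds that carry an almost toric fibration over a disk \cite{LS,LMN}. Write $E(a,b)\subset\C^2$ for the open ellipsoid whose axes have areas $a$ and $b$. The \textbf{ellipsoid embedding function} is
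\[
c_M(z)=\inf\{\lambda>0\mid E(1,z)\text{ embeds symplectically in }(M,\lambda\omega)\},\qquad z\geq1.
\]
It is continuous and is bounded below by the volume obstruction $\sqrt{z/\vol}$. It has an \textbf{infinite staircase} if it has infinitely many nonsmooth points, as McDuff and Schlenk found for $\CP^2$ \cite{MSch}.

When $\per^2\geq4\vol$, define $A\geq B>0$ by
\begin{equation}\label{eq:AB}
A+B=\per,\qquad AB=\vol,
\end{equation}
and call $\acc(M)=A/B$ the \textbf{accumulation point}. We say that $M$ has a \textbf{full filling at the accumulation point} if $c_M$ equals the volume obstruction there. Equivalently, $E(tA,tB)$ embeds in $M$ for all $t<1$. The accumulation point theorem of Cristofaro-Gardiner, Holm, Mandini, and Pires says that if $c_M$ has an infinite staircase, then $\acc(M)$ is defined, the nonsmooth points converge to it, and there is a full filling there \cite[Theorem 1.13 and Section 1.3]{CGHMP}; see also \cite[Section 1.2]{CGMM}.

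Magill \cite{Mag} proposed a geometric explanation of these full fillings. As in that paper, an \textbf{almost toric base diagram} is a convex polygon with nodes, each joined to the boundary by a straight cut along its eigenline. It is in \textbf{standard position} if it has a Delzant vertex at the origin $O$, free of cuts, whose two edges lie on the positive axes. We call these the axis edges.

\begin{definition}[\cite{Mag}]
Diagrams $Q_k$ in standard position \emph{converge nontrivially} to a triangle with legs on the axes if the polygons converge to it in the Hausdorff sense, the axis edges converge to its legs, and no polygon is repeated infinitely often.
\end{definition}

The main theorems of \cite{Mag} state that such a sequence gives a full filling at the accumulation point, and that the converse holds for the one-point blowups $H_b$ of $\CP^2$. The proof of the converse goes case by case through the classification of staircases for $H_b$ in \cite{MMW,MPW}, and builds on the mutation sequences of \cite{CV,CGHMP,M1,M2}. Magill conjectured that the converse holds whenever $M$ has a diagram in standard position. Beyond $H_b$, this was known for the monotone staircases \cite{CV,CGHMP}, for one form on $S^2\times S^2$ \cite{REU}, and for a family of two-point blowups announced in \cite{Mag}. We prove the conjecture, without assuming that $M$ has a diagram.

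\begin{mainthm}\label{thm:A}
Suppose that $\acc(M)$ is defined. The following are equivalent:
\begin{enumerate}
\item $M$ has a full filling at its accumulation point.
\item $M$ has a sequence of almost toric base diagrams in standard position that converges nontrivially to a triangle.
\end{enumerate}
\end{mainthm}

\begin{rmk}
Neither the definition above nor the one in \cite{Mag} requires different cuts to end at different points. In our diagrams, cuts with different directions may end at the same vertex. We do not claim that this can always be avoided.
\end{rmk}

Our other results restrict which $M$ can have a staircase.

\begin{mainthm}\label{thm:B}
If $c_M$ has an infinite staircase, then $\acc(M)$ is irrational.
\end{mainthm}

\begin{mainthm}\label{thm:C}
Suppose that $[\omega]$ is a multiple of a rational class. Then $c_M$ has an infinite staircase if and only if $M$ is monotone and $c_1^2\geq5$.
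\end{mainthm}

There are six such monotone manifolds, and their staircases are known \cite{MSch,CGHMP,CV}. What is new is that there are no others. Both theorems pass to convex toric domains.

\begin{maincor}\label{cor:D}
Suppose that the convex toric domain of a polygon $Q$ has a finite weight expansion and an infinite staircase. Then its accumulation point is irrational. If $Q$ has rational vertices, then a scaling of $Q$ is reflexive.
\end{maincor}

The second statement was conjectured in \cite{CGHMP}, and Cristofaro-Gardiner proved it for ellipsoids \cite{CG}. The first answers a question of Cristofaro-Gardiner, Magill, and McDuff \cite[Section 1.4]{CGMM} for finite weight expansions. We do not treat infinite ones. The delicate case of Theorem~\ref{thm:B} includes the targets $E(1,4/3)$ and $H_{1/5}$, which were settled by separate arguments in \cite{CG} and \cite{MPW}.

The proof of Theorem~\ref{thm:A} uses no classification. In Section~\ref{sec:bases} we encode a diagram by an exceptional basis of a lattice, with one vector for each node. In Section~\ref{sec:sweep} we push the nodes along their eigenlines toward the hypotenuse of the limiting triangle, performing a braid move whenever two of them collide. The full filling keeps the nodes away from the axes, and the Hodge index theorem controls the end of the process. We then return the nodes to the boundary along lines almost parallel to the hypotenuse. Section~\ref{sec:rat} proves Theorem~\ref{thm:B}, and Section~\ref{sec:classes} proves Theorem~\ref{thm:C} and Corollary~\ref{cor:D}.

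Several ingredients come from earlier work. Nodal slides and visible surfaces are due to Symington \cite{S}, and sliding nodes according to a height function also appears in \cite{Sch}. The curves attached to nodes are those of McDuff--Siegel \cite{MSi}, and our bases play the role of the triples in \cite{M2}. Exceptional bases are related to Lefschetz fibrations in \cite{HT} and to log Calabi--Yau surfaces in \cite{Bou}. The sum-of-squares test in Section~\ref{sec:rat} is a version of the error vector of \cite{MSch}.

\section{Exceptional bases}\label{sec:bases}

In this section we translate between base diagrams and linear algebra. The outcome is Proposition~\ref{prop:dict}.

\subsection{Background on rational surfaces}
We identify $H^2(M)$ with $H_2(M)$ and write $\omega$ for $[\omega]$. A class is \emph{exceptional} if it is represented by an embedded symplectic sphere of square $-1$. It is \emph{numerically exceptional} if $C^2=-1$ and $c_1(C)=1$. We use three standard facts.

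\smallskip
\noindent(F1) Since $b_2^+=1$, every real class satisfies $\vol\cdot C^2\leq\omega(C)^2$, with equality only for multiples of $\omega$.

\smallskip
\noindent(F2) A numerically exceptional class with $\omega(C)>-\per$ is represented by a $J$-holomorphic curve for every tame $J$. This follows from the wall-crossing formula and Taubes' theorem, because $-c_1-C$ has negative area \cite[Chapter 13]{MSa}. In particular, no numerically exceptional class has area zero.

\smallskip
\noindent(F3) Let $a/b$ be rational. Repeatedly subtract the smaller of the two numbers from the larger, until one is zero. The numbers subtracted are the \emph{weights} $w_i$ of $(a,b)$. They satisfy $\sum w_i^2=ab$, and $\sum w_i=a+b-1$ if $a,b$ are coprime integers. The following are equivalent \cite{McE,LL,CGHMP}:
\begin{itemize}
\item $E(ta,tb)$ embeds in $M$ for all $t<1$;
\item balls of sizes $tw_i$ embed disjointly in $M$ for all $t<1$;
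\item the class $\omega-\sum w_iE_i$ on the blowup has nonnegative square and is nonnegative on all exceptional classes.
\end{itemize}

\begin{lemma}\label{lem:unique}
Let $M,M'$ be rational with $\per>0$. If there is an isometry $H_2(M;\Z)\cong H_2(M';\Z)$ preserving $c_1$ and $\omega$, then $M$ and $M'$ are symplectomorphic.
\end{lemma}

\begin{proof}
Minimal rational manifolds are determined by their areas \cite[Chapter 13]{MSa}. Otherwise, let $C$ be a numerically exceptional class of least positive area, which exists by (F1). Represent it by a $J$-holomorphic curve with $J$ generic. Since $C^2<0$, some component is an exceptional sphere, and by minimality this is the whole curve. The same applies to the image of $C$ in $M'$. Blow down both spheres, apply induction, and use the uniqueness of blowups of a given size \cite{McD}.
\end{proof}

\subsection{Bases and moves}
Let
\[
\Lambda=\{(C,p,q)\in H_2(M;\Z)\oplus\Z^2\mid c_1(C)=p+q\},\qquad \chi(e,e')=pq'-C\cdot C'.
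\]
This lattice has rank $N=b_2(M)+1$. To $e=(C,p,q)\in\Lambda\otimes\R$ we attach
\[
h=\omega(C),\qquad \ell_e(x,y)=px+qy-h,\qquad L_e=\{\ell_e=0\},\qquad v_e=(q,-p).
\]
We set $\la e,e'\ra=\chi(e',e)-\chi(e,e')=p'q-pq'=d\ell_{e'}(v_e)$.

A basis $e_1,\dots,e_N$ of $\Lambda$ is \textbf{exceptional} if each $(p_j,q_j)$ is primitive, $\chi(e_j,e_j)=1$, and $\chi(e_i,e_j)=0$ for $i<j$. Then $\chi(e_j,e_i)=\la e_i,e_j\ra$ for $i<j$. Each member has $C^2=pq-1$, so (F1) gives
\begin{equation}\label{eq:hodge}
h^2\geq\vol\,(pq-1).
\end{equation}
By (F2), its line $L_e$ is never a coordinate axis.

Each member defines an affine shear $\sigma_e(P)=P+\ell_e(P)v_e$, which fixes $L_e$ pointwise and turns directions clockwise. Let $\tilde\sigma_e\colon\R\to\R$ be the lift of its action on angles that has fixed points. We abbreviate $\sigma_j=\sigma_{e_j}$, and similarly $\ell_j$ and $L_j$. Put $\sigma=\sigma_1\cdots\sigma_N$. An exceptional basis is \textbf{admissible} if $\tilde\sigma_1\cdots\tilde\sigma_N(\pi/2)=-\pi$.

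A \textbf{move} replaces two neighbors $(e,e')$, with $k=\la e,e'\ra$, by
\[
(e'-ke,\ e)\qquad\text{or}\qquad(e',\ e-ke').
\]
We also change signs of basis vectors freely. The two moves are mutually inverse and give exceptional bases. Each keeps one vector and replaces the other, and the new pair has $\la\cdot,\cdot\ra=-k$. The first move replaces $L_{e'}$ by $\sigma_e(L_{e'})$, so it replaces $\sigma_{e'}$ by $\sigma_e\sigma_{e'}\sigma_e^{-1}$. Hence moves preserve $\sigma$ and admissibility. Carrying the last vector to the front while keeping all the others replaces $L_N$ by $\sigma(L_N)$. We call this operation, or its inverse, a \emph{rotation}.

\begin{lemma}\label{lem:descent}
Let $(e,e')$ be neighbors with $k=\la e,e'\ra>0$, and let $\lambda$ be a linear functional that is positive on both. Suppose that $\Theta=\lambda(e')e-\lambda(e)e'$ has $\chi(\Theta,\Theta)>0$. Let $\lambda_0\leq\lambda_1$ be the two values of $\lambda$. Then $k\lambda_0<2\lambda_1$, and the move keeping the vector with value $\lambda_0$ strictly decreases $|\lambda|$ on the other.
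\end{lemma}

\begin{proof}
We have $0<\chi(\Theta,\Theta)=\lambda_0^2+\lambda_1^2-k\lambda_0\lambda_1$. So $k\lambda_0<2\lambda_1$, and $|\lambda_1-k\lambda_0|<\lambda_1$.
\end{proof}

For the next lemma, let $A,B$ be any real numbers with $A+B=\per$. Put $X=(A,0)$, $Y=(0,B)$, and $\Omega=(\omega,B,A)\in\Lambda\otimes\R$. Then
\begin{equation}\label{eq:Omega}
\chi(e,\Omega)=\ell_e(X),\qquad \chi(\Omega,e)=\ell_e(Y).
\end{equation}
Given an exceptional basis, write $\Omega=\sum\kappa_je_j$, and set $\Omega_j=\sum_{i\leq j}\kappa_ie_i$ and $X_j=X-v_{\Omega_j}$.

\begin{lemma}\label{lem:fold}
\begin{enumerate}
\item We have $\kappa_j=\ell_j(X_{j-1})=\ell_j(X_j)$ and $X_j=(\sigma_1\cdots\sigma_j)^{-1}X$. In particular, $\sigma(0,y)=(\per-y,0)$ for all $y$.
\item Suppose the basis is admissible. Let $\Gamma$ be a polygonal path from $X$ to $Y$ whose direction decreases monotonically from $\pi$ to $\pi/2$, and let $Z_j\in L_j$ be points occurring in order along $\Gamma$. For each $j$, apply $\sigma_1\cdots\sigma_j$ to the part of $\Gamma$ between $Z_j$ and $Z_{j+1}$, where $Z_0=X$ and $Z_{N+1}=Y$. The result is a closed convex curve lying weakly to the right of each of its segments, including those of length zero.
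\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Omega}, $\ell_j(X)=\kappa_j+\la\Omega_{j-1},e_j\ra$. This says $\kappa_j=\ell_j(X_{j-1})$, and so $X_j=\sigma_j^{-1}X_{j-1}$. Since $X_N=Y$ and $B$ is arbitrary, (1) follows. In (2), the new path is continuous because $\sigma_j$ fixes $Z_j$, and it closes up because $\sigma(Y)=X$. By admissibility, its direction decreases monotonically from $\pi$ to $-\pi$. This implies the claim.
\end{proof}

\subsection{Bases and diagrams}
If $q_j>0$, then $L_j$ meets the $y$-axis at the \emph{height} $y_j=h_j/q_j$.

\begin{lemma}\label{lem:visible}
Let $Q$ be a diagram for $M$ in standard position in which $O$ is the only corner of the base, so that all other vertices are produced by cuts. Number the nodes in the order in which their cuts are met on going clockwise from $O$. Then there is an admissible basis with all $q_j>0$ such that $\sigma_1\cdots\sigma_{j-1}(L_j)$ is the eigenline of the $j$-th node. The height $y_j$ is the affine distance along $\partial Q$ from $O$ to the end of the $j$-th cut.
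\end{lemma}

\begin{proof}
Join $O$ to the $j$-th node by a path $\gamma_j$ that follows the boundary clockwise and crosses the earlier cuts. Take the paths disjoint away from $O$, with later paths closer to the boundary. (Nodes on a common cut are numbered starting with the innermost.) Continue the affine coordinates $(x,y)$ along $\gamma_j$. In these coordinates the boundary is the $y$-axis, and the eigenline is a line $p_jx+q_jy=h_j$ through $(0,y_j)$ with $q_j>0$.

The circles generated by $p_jx+q_jy$ in the fibers over $\gamma_j$ collapse at $O$ and at the node. They sweep out a cycle $C_j$ of area $h_j$; compare \cite[Section 7]{S} and \cite[Section 5]{MSi}. Near $O$, this cycle is the cone on a $(p_j,q_j)$ torus knot. The preimage of the boundary is dual to $c_1$ \cite[Proposition 8.2]{S}, and it meets $C_j$ only at $O$, so $c_1(C_j)=p_j+q_j$.

For $i<j$, the cycles $C_i$ and $C_j$ meet only at $O$. Their intersection number is the linking number of the two knots, which is $p_iq_j$. The same holds for $C_j$ and a push-off, except that the node contributes $-1$. So $C_j^2=p_jq_j-1$.

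Thus the vectors $e_j=(C_j,p_j,q_j)$ have a unitriangular Gram matrix. The number of nodes is the Euler characteristic of $M$ minus one, which is $N$, so these vectors form a basis. It is admissible because the direction of $\partial Q$ decreases from $\pi/2$ to $-\pi$.
\end{proof}

\begin{example}
For $\CP^2$ with a line $H$ of area $1$, the standard triangle with two nodal trades gives $e_1=(H,2,1)$ and $e_2=(2H,5,1)$. The lines are $2x+y=1$ and $5x+y=2$.
\end{example}

\begin{prop}\label{prop:dict}
\begin{enumerate}
\item If $\acc(M)$ is defined, there is an admissible basis with all $q_j>0$ and $0\leq y_1\leq\dots\leq y_N<\per$.
\item If an admissible basis has all $q_j>0$ and $0<y_1\leq\dots\leq y_N<\per$, then $M$ has a diagram in standard position whose vertical and horizontal axis edges have lengths $y_1$ and $\per-y_N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $b_2(M)\leq2$, then $M$ is toric. Perform nodal trades away from $O$ and apply Lemma~\ref{lem:visible}.

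Otherwise we may take $\omega$ in reduced form \cite{KK}. After scaling, $\omega=(1+b_1)H-\sum_{i=1}^nb_iE_i$, with $b_1\geq\dots\geq b_n>0$, $b_2<1$, and $b_2+b_3\leq1$. For $I\subset\{2,\dots,n\}$, put
\[
g(x)=1+b_1-x-\sum_{i\in I}\max(x-1+b_i,0)-\sum_{i\geq2,\ i\notin I}\max(b_i-x,0).
\]
If $g(0),g(1)>0$, then the region under the graph of $g$ over $[0,1]$, with vertical cuts at the kinks, is a diagram for $M$. It comes from the trapezoid of the one-point blowup by almost toric blowups on the two vertical edges \cite[Section 5.4]{S}.

We claim that some $I$ gives $g(0),g(1)\geq0$. Let
\[
d=g(0)+g(1)=\per-2,\qquad S=\sum_{i\geq2}b_i(1-b_i)=\vol-d.
\]
The inequality $\per^2\geq4\vol$ says $S\leq1+d^2/4$. Take $I\ni2$ maximal with $g(1)\geq0$, and suppose $g(0)<0$. Then some $i\geq3$ is not in $I$, so $d<g(1)\leq\min(b_3,b_1-b_2)$. Hence $|d|<2$, and
\[
\sum_{i\geq3}b_i=1+2b_1-b_2-d\geq1+b_2+|d|,
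\]
with strict inequality if $d\geq0$. Since $1-b_3\geq\max(b_2,1-b_2)$, we obtain
\[
S\geq b_2(1-b_2)+\max(b_2,1-b_2)(1+b_2+|d|)\geq1+\frac{|d|}2\geq1+\frac{d^2}4 .
\]
The first inequality is strict if $d=0$, and the last is strict otherwise. This contradiction proves the claim.

Now increase $b_1$ by $s>0$, which adds $s$ to $g$. Perform nodal trades away from $O$ and apply Lemma~\ref{lem:visible}. The cycles vary continuously with $s$, so the basis does not depend on $s$. Letting $s\to0$ gives heights in $[0,\per-1]$, as required.

(2) We first arrange that $\la e_j,e_{j+1}\ra\leq0$ whenever $y_j=y_{j+1}$. If this fails, take $\lambda=q$ in Lemma~\ref{lem:descent}. Then $\Theta=(C,p,0)$ with $p\neq0$ and $\omega(C)=0$, so $\chi(\Theta,\Theta)=-C^2>0$ by (F1). The new line passes through $(0,y_j)$ and is not the $y$-axis, so it has $q\neq0$. Thus the heights are unchanged and $\sum q_j$ decreases. This can happen only finitely often.

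Choose $y\in(y_N,\per)$. Apply Lemma~\ref{lem:fold}(2) to the path from $(\per-y,0)$ through $O$ to $(0,y)$, with $Z_j=(0,y_j)$. We get a convex polygon $Q$ with a Delzant vertex at $O$ and axis edges of the stated lengths. At the image of $Z_j$, draw a short cut in the direction $d(\sigma_1\cdots\sigma_{j-1})v_{e_j}$, ending in a node. This direction lies to the right of the boundary direction both before and after the $j$-th shear. At a vertex with several cuts, the condition $\la e_j,e_{j+1}\ra\leq0$ says that consecutive cuts turn counterclockwise. So all cuts point into $Q$ and occur in the order of their indices. Regluing along the cuts straightens every vertex except $O$. Hence $Q$ is a diagram for some $(M',\omega')$ \cite[Theorem 5.2]{S}, which is rational by \cite{LS}.

Lemma~\ref{lem:visible} gives an exceptional basis for $M'$ with the same functions $\ell_j$, and hence the same Gram matrix. So there is an isometry $\Lambda\cong\Lambda'$ preserving $p$, $q$, and $h$. The sublattice $\{q=0\}$ is $H_2$, and on it $\chi=-C\cdot C'$ and $p=c_1(C)$. Lemma~\ref{lem:unique} shows that $M'$ is symplectomorphic to $M$.
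\end{proof}

\section{Triangle convergence}\label{sec:sweep}

In this section we prove Theorem~\ref{thm:A}. Assume that $M$ has a full filling at its accumulation point, and take $A,B$ as in \eqref{eq:AB}. Let $\Delta$ be the triangle $OXY$, and put
\[
f=\frac xA+\frac yB,\qquad \beta(e)=\ell_e(Y)-\ell_e(X)=qB-pA=\vol\cdot f(v_e).
\]
Then $\ell_\Omega=\vol\,(f-1)$. All bases below are admissible.

A basis vector $e$ is \textbf{crossing} if $L_e$ meets the interior of $\Delta$ and $\ell_e(X)\leq0\leq\ell_e(Y)$. Then $\beta(e)>0$. The segment $L_e\cap\Delta$ runs from a \emph{foot} on the legs of $\Delta$ to a \emph{head} on the hypotenuse $XY$. The \textbf{velocity} of $e$ is $u(e)=q/\beta(e)$. Along $L_e$ we have $dx/df=\vol\cdot u(e)$, so $|u|$ is large exactly when $L_e$ is nearly parallel to $XY$. For crossing vectors,
\begin{equation}\label{eq:vel}
\la e,e'\ra=\frac{\beta q'-\beta'q}A=\frac{\beta\beta'}A\,(u'-u).
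\end{equation}

For $0\leq t\leq1$, let $\Gamma_t$ be the path through $X,\ tX,\ tY,\ Y$. We call $t$ its \emph{level} and the middle segment its \emph{chord}. For crossing $e$, let $Z_t(e)\in\Gamma_t$ be the point of $L_e\cap\Delta$ where $f=t$, or the foot if there is no such point. A list of consecutive crossing vectors is \textbf{$t$-sorted} if the points $Z_t(e)$ occur in order along $\Gamma_t$, with ties allowed.

We state the two main steps and deduce the theorem from them.

\begin{prop}\label{prop:up}
For every $U'$ there is a basis that consists, in order, of vectors whose lines contain $X$, a $t$-sorted list of crossing vectors with $|u|\geq U'$ for some $t\in[0,1]$, and vectors whose lines contain $Y$.
\end{prop}

\begin{prop}\label{prop:down}
For every $\eps>0$ there is $U'$ with the following property. Any $t$-sorted list of crossing vectors with $|u|\geq U'$ can be changed by moves into a $0$-sorted list in which every foot is within $\eps$ of $X$ or $Y$.
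\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The implication $(2)\Rightarrow(1)$ is the first main theorem of \cite{Mag}. Assume (1), and apply the two propositions with $\eps$ small. Rotate to the end of the basis the initial vectors whose lines contain $X$, followed by those whose feet lie on the $x$-axis. By Lemma~\ref{lem:fold}(1), a line through $(x,0)$ becomes a line through $(0,\per-x)$. After sign changes, all $q_j$ are positive and
\[
B-\eps\leq y_1\leq\dots\leq y_N\leq B+\eps .
\]
Proposition~\ref{prop:dict}(2) gives a diagram whose axis edges have lengths at least $A-\eps$ and $B-\eps$. These lengths sum to at most $A+B$, so they converge to $A$ and $B$ as $\eps\to0$. The polygons are convex, lie in the quadrant, and have the same area as $\Delta$. Hence they converge to $\Delta$.

A polygon repeated infinitely often would equal $\Delta$. But $\Delta$ is not a diagram for $M$, since it has either an irrational edge or affine perimeter greater than $A+B$.
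\end{proof}

\subsection{Lines and collisions}
The full filling enters only through the next lemma.

\begin{lemma}\label{lem:cross}
If the line of a basis vector $e$ meets $\Delta\setminus XY$, then $e$ or $-e$ is crossing.
\end{lemma}

\begin{proof}
The line is not an axis. So if the conclusion fails, then up to sign $p,q>0$ and $0\leq h<\min(pA,qB)$. We have $h\neq0$ by (F1), because $C\neq0$ and $C^2=pq-1\geq0$. Put $s=h/(pq)$. Then $sq<A$ and $sp<B$. By (F3) and the full filling, we may blow up $M$ with sizes $sw_i$, where the $w_i$ are the weights of $(q,p)$. This blowup has perimeter $\per-s(p+q-1)>0$. The class $C-\sum w_iE_i$ is numerically exceptional and has area $h-spq=0$, contradicting (F2).
\end{proof}

\begin{lemma}\label{lem:finite}
Fix $t<1$ and $\beta_0$. The crossing vectors with $\beta\leq\beta_0$ whose lines meet $t\Delta$ have only finitely many values of $(p,q)$.
\end{lemma}

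\begin{proof}
Otherwise there is a sequence of them with $|q|\to\infty$ and $p/q\to B/A$. Evaluating $\ell_e$ at a point of $L_e\cap t\Delta$ gives $\limsup|h/q|\leq tB$. But \eqref{eq:hodge} gives $\liminf|h/q|\geq B$.
\end{proof}

\begin{lemma}\label{lem:collide}
Let $(e,e')$ be crossing neighbors with $u(e)<u(e')$, whose lines meet at a point $Z\in\Delta\setminus XY$. Finitely many of the moves of Lemma~\ref{lem:descent}, with $\lambda=\beta$, turn them into crossing vectors $(\tilde e,\tilde e')$ whose lines contain $Z$ and which satisfy
\[
u(\tilde e')\leq u(e)<u(e')\leq u(\tilde e).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:vel}, $k=\la e,e'\ra>0$. Put $t=f(Z)<1$. The vector $\Theta$ of Lemma~\ref{lem:descent} has $\beta(\Theta)=0$, so $\ell_\Theta=\mu(f-t)$ for some $\mu\neq0$. By (F1),
\[
\chi(\Theta,\Theta)\geq\mu^2(1-t^2)/\vol>0 .
\]
So there is a move that lowers $|\beta|$. The new line contains $Z$, so by Lemma~\ref{lem:cross} we may sign the new vector to be crossing. Repeat while the pair has $\la\cdot,\cdot\ra>0$. By Lemma~\ref{lem:finite}, this stops at a pair with $\la\tilde e,\tilde e'\ra=-k$.

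Write $e$ or $e'$ as $a\tilde e+a'\tilde e'$ with integers $a,a'$. Then $a^2+a'^2-kaa'=1$, so $aa'\geq0$. As $\beta>0$, both coefficients are nonnegative. Hence $u(e)$ and $u(e')$ lie between $u(\tilde e')$ and $u(\tilde e)$.
\end{proof}

\subsection{The upward sweep}
Start with the basis of Proposition~\ref{prop:dict}(1), and rotate the vectors with $y_j>B$ to the front. The vectors with $y_j=B$ are now at the end, and we never touch them. By Lemma~\ref{lem:cross}, the others form, after sign changes, a $0$-sorted list of crossing vectors $e_1,\dots,e_m$.

Now increase $t$ from $0$ toward $1$. A \emph{collision} is a pair of neighbors $(e,e')$ that occupy the same point of the chord and have $u(e)<u(e')$. The list stays $t$-sorted as long as there is no collision. We resolve collisions one at a time by Lemma~\ref{lem:collide}, which keeps the list $t$-sorted. Every move decreases $\sum_{j\leq m}\beta(e_j)$. By Lemma~\ref{lem:finite}, only finitely many moves occur below any level $t<1$, so the sweep reaches every such level.

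For $t$ near $1$, all the points $Z_t(e_j)$ with $j\leq m$ lie on the chord. Call an index $i$ \emph{quiet} if only finitely many moves occur at the positions $(i,i+1)$. For $1\leq i<m$, let $d_i(t)\geq0$ be the horizontal distance between $Z_t(e_i)$ and $Z_t(e_{i+1})$.

\begin{lemma}\label{lem:gap}
Suppose that $i$ is quiet and $d_i(t)/(1-t)\to\infty$ as $t\to1$. Then either $L_1,\dots,L_i$ all contain $X$ for all $t$ near $1$, or $L_{i+1},\dots,L_N$ all contain $Y$ for all $t$ near $1$.
\end{lemma}

\begin{proof}
We have $X_N=Y$, and the lines $L_j$ with $j>m$ contain $Y$. So Lemma~\ref{lem:fold}(1) gives $\Omega_m=\Omega$. Apply Lemma~\ref{lem:fold}(2) to $\Gamma_t$. The point $X$ lies to the right of each folded piece of the chord, which says that $f(X_j)\geq t$ for $0\leq j\leq m$. Equivalently,
\[
\beta(\Omega_j)\leq(1-t)\vol .
\]

Parametrize the chord from $tX$ to $tY$ by $[0,1]$. Define a function $g$ on it by $g=\ell_{\Omega_j}$ between $Z_t(e_j)$ and $Z_t(e_{j+1})$, for $0\leq j\leq m$, where the first and last pieces extend to the ends. This function is continuous, with $g(0)=0$ and $g(1)=-(1-t)\vol$. Its slopes are $t\beta(\Omega_j)\leq(1-t)\vol$. Therefore $|g|\leq2(1-t)\vol$ everywhere.

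Moves at other positions preserve the spans of $e_1,\dots,e_i$ and of $e_{i+1},\dots,e_N$. So $\Omega_i$ is eventually constant. The fixed affine function $\ell_{\Omega_i}$ is $O(1-t)$ on a segment of the chord that is much longer than $1-t$. Hence it is constant along the chord and vanishes on $XY$. So for some real $s$ we have $\Omega_i-s\Omega=(C,0,0)$, with $\omega(C)=0$.

By \eqref{eq:Omega}, $\Omega$ is $\chi$-orthogonal on both sides to $\Omega_i$ and to itself. By triangularity, $\chi(\Omega_i,\Omega_i)=\chi(\Omega_i,\Omega)=0$. So $C^2=0$, and (F1) gives $C=0$. Thus $\Omega_i=s\Omega$. If $s=0$, then $\kappa_j=0$ for $j\leq i$, and otherwise $\kappa_j=0$ for $j>i$. Lemma~\ref{lem:fold}(1) now gives the two alternatives.
\end{proof}

\begin{prop}\label{prop:end}
For $t$ near $1$, the basis consists of fixed vectors whose lines contain $X$, then a nonempty block $e_{i+1},\dots,e_j$ of crossing vectors, then fixed vectors whose lines contain $Y$. Moreover, one of the following holds.
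\begin{enumerate}
\item There are finitely many moves, and all lines of the block contain one interior point $P$ of $XY$.
\item There are infinitely many moves at each pair of adjacent positions in the block, and $j\geq i+2$. Every vector of the block has $\beta$ bounded and $|q|\to\infty$, and hence $|u|\to\infty$. Eventually $u(e_{i+1})$ increases to $+\infty$ and $u(e_j)$ decreases to $-\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose there are finitely many moves. Then the final list is $1$-sorted, and Lemma~\ref{lem:gap} applies between any two distinct heads. So at most one interior point of $XY$ is a head. At least one is, since otherwise $\sigma(Y)=X$ would force $X=Y$. This gives (1).

Suppose there are infinitely many moves. Label the vectors, and let a new vector inherit the label of the one it replaces. If a label is replaced infinitely often, then its $\beta$ strictly decreases each time. So its values of $(p,q)$ are distinct, and $|q|\to\infty$.

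A label that is replaced only finitely often takes part in only finitely many moves. Otherwise it would be kept infinitely often against a label with $|q|\to\infty$. Then $k\to\infty$ by \eqref{eq:vel}, contradicting the bound $k\lambda_0<2\lambda_1$ of Lemma~\ref{lem:descent}.

Take a maximal nonempty run $i+1,\dots,j-1$ of indices that are not quiet. By the above, all of $e_{i+1},\dots,e_j$ have $|q|\to\infty$. By Lemma~\ref{lem:collide}, a collision raises the velocity in its first position and lowers the velocity in its second. Since $i$ and $j$ are quiet, eventually $u(e_{i+1})$ increases to $+\infty$ and $u(e_j)$ decreases to $-\infty$.

If $i\geq1$, then $u(e_i)$ is eventually nonincreasing. So the nonnegative function $d_i$ has derivative $\vol\,(u(e_i)-u(e_{i+1}))\to-\infty$, and hence $d_i(t)/(1-t)\to\infty$. Two colliding lines are distinct and meet off $XY$, so they cannot both contain $Y$. Lemma~\ref{lem:gap} therefore shows that $L_1,\dots,L_i$ contain $X$. For the same reason these lines eventually do not collide with each other, so they are fixed. The same argument applies at the index $j$ if $j<m$. This gives (2).
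\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
In case (2) of Proposition~\ref{prop:end}, take $t$ close to $1$.

In case (1), the map $\tau=\sigma_{i+1}\cdots\sigma_j$ fixes $P$ and sends $Y$ to $X$. So $d\tau\in SL_2(\Z)$ preserves the direction of $XY$, with a negative eigenvalue. A rotation within the block replaces one line $L$ by $\tau^{\pm1}(L)$. Hence we can apply any power of $\tau$ to all lines of the block.

If $d\tau\neq-\mathrm{Id}$, then it is hyperbolic or parabolic. In the hyperbolic case its eigendirections are irrational. In both cases, large powers of $\tau$ or of $\tau^{-1}$ make every line of the block nearly parallel to $XY$, and not equal to it.

Suppose $d\tau=-\mathrm{Id}$. Then rotations within the block do not change the lines. Carry the first vector $e$ of the block to the end, keeping $e$ in each move. This applies $\sigma_e$ to all lines of the block. So we can apply any element of the group generated by the shears of the block. By the theorem of Moishezon and Livn\'e \cite{Moi}, a factorization of the identity of $SL_2(\Z)$ into positive Dehn twists is Hurwitz equivalent to a standard one, and so its factors generate $SL_2(\Z)$. We apply this to the factorization of $d\tau^2$. We may therefore use a high power of a shear in a rational direction close to, but different from, that of $XY$.

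In every case the new lines contain $P$. After sign changes they form a $1$-sorted list of crossing vectors with $|u|\geq U'$.
\end{proof}

\subsection{The downward sweep}
We now return the nodes to the axes. The difficulty is that a move between two nearly horizontal vectors pointing in opposite directions can produce a steep one.

\begin{proof}[Proof of Proposition~\ref{prop:down}]
Choose $U$ so large that a crossing vector with $u\geq U$ has its foot within $\eps$ of $Y$ on the $y$-axis, and one with $u\leq-U$ has its foot within $\eps$ of $X$ on the $x$-axis.

Decrease the level from $t$ to $0$. The list can stop being sorted only when neighbors $(e,e')$ occupy the same point $Z$, which is not their foot, and $u(e)>u(e')$. Then $k=-\la e,e'\ra>0$, and we replace the pair by $(e'+ke,e)$ or by $(e',e+ke')$. The new vector is crossing, its line contains $Z$, and its velocity lies between $u(e')$ and $u(e)$. The two labels change places, and the new pair has $\la\cdot,\cdot\ra>0$. We are free to choose which vector to keep.

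\emph{Splitting the list.} Take a vector with largest $|q|$. If $q>0$, put it and all later vectors into a part $\mathcal Y$. If $q<0$, put it and all earlier vectors into a part $\mathcal X$. Repeat with the vectors that remain. The list is then $\mathcal X$ followed by $\mathcal Y$. Every $w\in\mathcal Y$ with $q(w)<0$ is preceded in $\mathcal Y$ by some $v$ with $q(v)\geq|q(w)|$, and the mirror statement holds for $\mathcal X$.

We will choose the moves in $\mathcal Y$ so that they terminate and its first vector always has $u\geq U$. Formula \eqref{eq:vel} is symmetric under $q\mapsto-q$ combined with reversal of the list. So the mirror argument keeps $u\leq-U$ for the last vector of $\mathcal X$. No move then occurs between the two parts. At level $0$ the list is sorted along the legs, so every foot is within $\eps$ of $X$ or $Y$.

\emph{Guards.} Call a vector \emph{fast} if $u\geq U$, and \emph{slow} otherwise. Let $v$ be fast and $w$ slow. By \eqref{eq:vel}, the velocity $u^*$ of $w+|\la v,w\ra|v$ satisfies
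\[
\frac1{u(v)-u^*}=\frac1{u(v)-u(w)}+\frac{\beta(v)^2}A .
\]
Say that $v$ \emph{guards} $w$ if $u^*\geq U$. Since $u^*$ is an increasing function of $u(w)$, the velocities guarded by $v$ form an interval with right endpoint $U$. These intervals are nested, and we call $v$ \emph{stronger} if its interval is larger.

We claim that if $U'$ is large, then $v$ guards $w$ whenever $u(v)\geq U'$, $u(w)\leq-U'$, and $q(v)\geq|q(w)|$. Put
\[
k=|\la v,w\ra|=\bigl(\beta(v)|q(w)|+\beta(w)q(v)\bigr)/A .
\]
If $k\geq2$, then $q(w+kv)\geq(k-1)q(v)$ and $\beta(w+kv)\leq(k+1)q(v)/U'$. So $u^*\geq U'/3$. If $k=1$, then $q(w+v)\geq0$ and $0<\beta(w+v)\leq2A/|q(w)|$. For bounded $q$, the positive values of $qB-pA$ are bounded away from zero. So as $U'\to\infty$, we get first $|q(w)|\to\infty$, then $\beta(w+v)\to0$, and then $u^*\to\infty$. This proves the claim.

\emph{The rule.} Call the initially fast vectors of $\mathcal Y$ \emph{sentinels}. Rank the labels, putting the sentinels first in order of strength and the others below them in any order. In each move, keep the vector of higher rank. If a sentinel is replaced, it ceases to be a sentinel and its label drops to the bottom. We maintain the following property:
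\[
\text{every slow vector of $\mathcal Y$ is preceded by a sentinel that guards it.}
\]
It holds initially by the claim, and it implies that the first vector of $\mathcal Y$ is fast.

Consider a move on $(e,e')$. If $e'$ is fast, then so are $e$ and the new vector. A sentinel can be lost only to an adjacent sentinel that is at least as strong, and this one guards everything the lost one did. If $e'$ is slow, then no sentinel is lost, and $e'$ has a guard $v$. If $v=e$, then $e$ is kept and the new vector is fast. Otherwise $v$ precedes the pair. It then guards each slow member of the new pair, since both have velocity at least $u(e')$. So the property persists.

\emph{Termination.} The ranking changes only finitely often, so we may assume it is fixed. Suppose inductively that finitely many moves occur among the top $r-1$ labels. After these moves, those labels keep their vectors and their relative order. The $r$-th label changes only when it passes one of them. Once it has passed such a label, the sign of $\la\cdot,\cdot\ra$ prevents it from passing back until it has changed again. It can change again only by passing the next such label in the same direction. So it passes them monotonically, and hence finitely often. By induction there are finitely many moves, and the sweep reaches level $0$.
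\end{proof}

\section{Rational accumulation points}\label{sec:rat}

By the accumulation point theorem, Theorem~\ref{thm:B} follows from the next statement.

\begin{prop}\label{prop:linear}
Suppose that $\acc(M)$ is rational and that $M$ has a full filling there. Then $c_M$ is linear on a one-sided neighborhood of $\acc(M)$, on each side.
\end{prop}

Scale $\omega$ so that $A$ and $B$ are coprime integers, with weights $w_1,\dots,w_r$. On the $r$-fold blowup of $M$, put
\[
F=2\Bigl(\omega-\sum w_iE_i\Bigr).
\]
Then $F^2=0$ and $c_1(F)=2$. By (F3), $F$ is nonnegative on exceptional classes. We will show that $F$ is the fiber class of a ruling, and that near $\acc(M)$ only components of fibers obstruct embeddings.

\subsection{The ruling}
Since $\acc(\CP^2)$ is irrational, the $r$-fold blowup has $b_2\geq3$, so it is a blowup of $\CP^2$.

\begin{lemma}\label{lem:fiber}
There is a standard basis $H,G_0,G_1,\dots,G_m$ of its homology, consisting of a line and disjoint exceptional classes, in which $F=H-G_0$.
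\end{lemma}

\begin{proof}
The classes $F$ and $c_1$ span a plane of signature $(1,1)$, whose complement is negative definite. So only finitely many $H$ with $H^2=1$ and $c_1(H)=3$ have $F\cdot H$ in a given bounded interval. Choose a standard basis minimizing $d=F\cdot H\geq0$, and write $F=dH-\sum m_iG_i$ with $m_0\geq m_1\geq\dots\geq0$. No Cremona move lowers $d$, so $d\geq m_0+m_1+m_2$. (If there are only two $G_i$, put $m_2=0$ and use the exceptional class $H-G_0-G_1$.) Then
\[
(m_0+m_1+m_2)(m_0+m_1-2m_2)\leq d^2-3dm_2\leq m_0^2+m_1^2-m_2(2+m_0+m_1),
\]
where the second inequality uses $d^2=\sum m_i^2$ and $\sum m_i=3d-2$. This simplifies to $m_0m_1-m_2^2+m_2\leq0$. So $m_1=0$ and $d=m_0=1$.
\end{proof}

From now on $G_i$ has $i\geq1$. The orthogonal complement of $F$ is spanned by $F$ and the $G_i$. The exceptional classes in it are the $G_i$ and the $F-G_i$. We may \emph{flip} $G_i$, that is, rename $F-G_i$ as $G_i$.

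Fix a side of $A/B$, taking the right side if $A=B$. For $(a,b)$ near $(A,B)$ with $a/b$ rational and on this side, the first $r$ weights are integral linear forms $w_i(a,b)$. The remaining weights are those of $(s,\delta)$, where $\delta=|Ba-Ab|$ and $s$ is a linear form with $s(A,B)=1$. We call these the \emph{tail}, and we denote their exceptional classes by $G_i$ with $i>m$.

Let $\tilde\omega$ be the class in (F3) for $(a,b)$, and put $\phi=\tilde\omega(F)$. Differentiating the identity $\sum w_i(a,b)^2+s\delta=ab$ at $(A,B)$ gives
\begin{equation}\label{eq:phi}
2\sum w_i\,w_i(a,b)=Ba+Ab-\delta,\qquad\text{so}\qquad\phi=2AB-Ba-Ab+\delta .
\end{equation}
The class $\tilde\omega$ is nonnegative on the exceptional classes orthogonal to $F$ exactly when
\begin{equation}\label{eq:fibers}
0\leq\tilde\omega(G_i)\leq\phi\quad(i\leq m),\qquad\delta\leq\phi .
\end{equation}
The last inequality says $a/A+b/B\leq2$, which implies the volume condition $ab\leq AB$.

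Let $G=C-\sum g_iE_i$ be one of the $G_i$ or $F-G_i$ with $i\leq m$. It differs from every $E_i$, so the $g_i$ are nonnegative. They are not all zero, by (F2), and so $\omega(C)=\sum g_iw_i>0$. Thus each inequality in \eqref{eq:fibers} has the form $\lambda(a,b)\leq\lambda(A,B)$, for a linear form $\lambda$ with $\lambda(A,B)>0$. Near $(A,B)$, on our side, these inequalities cut out the region below a single segment $\Sigma$ ending at $(A,B)$. By (F3) and continuity, Proposition~\ref{prop:linear} reduces to the following claim.

\smallskip
\emph{For $(a,b)\in\Sigma$ near $(A,B)$, every exceptional class $D$ with $n=D\cdot F>0$ has $\tilde\omega(D)\geq0$.}
\smallskip

Put $m_i=D\cdot G_i\in[0,n]$, $\rho_i=\tilde\omega(G_i)/\phi$, and $\nu=\tilde\omega^2/\phi^2=(AB-ab)/\phi^2$. The class $D-n\tilde\omega/\phi$ is orthogonal to $F$, so its square is $-\sum(m_i-n\rho_i)^2$. Hence
\begin{equation}\label{eq:test}
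\tilde\omega(D)<0\quad\Longleftrightarrow\quad n^2\nu+\sum_i(m_i-n\rho_i)^2<1 .
\end{equation}
Also, $D^2=-1$ and $c_1(D)=1$ give
\begin{equation}\label{eq:genus}
\sum_im_i(n-m_i)=(n-1)(2n+1).
\end{equation}

By \eqref{eq:phi}, $AB-ab=\phi-\delta-(a-A)(b-B)$. Along $\Sigma$, the quantities $\phi$, $\delta$, $a-A$, and $b-B$ are all proportional to the distance from $(A,B)$. If $\phi>\delta$ on $\Sigma$, then $\nu\to\infty$, and the claim follows from \eqref{eq:test}.

\subsection{The tangent case}
It remains to treat the case $\phi=\delta$ on $\Sigma$. Now $(a,b)=(A(1+\eps),B(1-\eps))$, so $\Sigma$ is tangent to the curve $ab=AB$. We have $\nu=1/(4AB)$, and the $\rho_i$ with $i\leq m$ are constant. The $\rho_i$ in the tail are the weights of $(s/\phi,1)$.

\begin{lemma}\label{lem:list}
In the tangent case $B=1$, and after flips the numbers $\rho_1,\dots,\rho_m$ are either
\begin{enumerate}
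\item $A$ copies of $\frac12-\frac1{2A}$ and $6-A$ copies of $\frac12$, with $3\leq A\leq6$; or
\item $A$ copies of $\frac1{2A}$ and four copies of $\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $0<\rho_i<1$ for $i\leq m$. Otherwise, some $G=C-\sum g_iE_i$ as above has area zero along $\Sigma$. Then $\sum g_iw_i(a,b)=g(Ba+Ab)$ for an integer $g>0$, and $\omega(C)=2gAB$. Put $g_i'=g_i-2gw_i$. The class
\[
G-gF=(C-2g\omega)-\sum g_i'E_i
\]
has square $-1$, and its first summand is orthogonal to $\omega$. So $\sum g_i'^2\leq1$ by (F1). By \eqref{eq:phi}, $\sum g_i'w_i(a,b)=g\delta$. The left side is $0$ or $\pm w_i(a,b)$ for some $i$. This is impossible, because $\delta$ is a nonzero form that vanishes at $(A,B)$.

Next consider the subtractions that define the weights. Suppose that the number which ends as $\delta$ was the smaller of the two at some step, and let $l<r$ be the last such step. Then $\delta=w_l(a,b)-\sum_{k>l}w_k(a,b)$. So the class $R=E_l-\sum_{k>l}E_k$ satisfies
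\[
R\cdot F=0,\qquad c_1(R)=R^2+2,\qquad \tilde\omega(R)=\phi .
\]
Write $R=\alpha F-\sum r_iG_i$. The last two equations give $\sum r_i(r_i-1+2\rho_i)=0$. Since $0<\rho_i<1$, every term with $r_i\neq0$ is positive. So $R^2=0$, which is false.

Hence the same number is subtracted at every step. This means that $B=1$, $r=A$, $\eps>0$, and $w_k(a,b)=1-\eps$ for all $k$. It follows that $\phi=2A\eps$ and
\[
\rho_i=\frac1{2A}\sum_{k=1}^AE_k\cdot G_i\qquad(i\leq m).
\]
Each $E_k$ has $E_k\cdot F=2$. By \eqref{eq:genus}, the vector $(E_k\cdot G_i)_i$ has entries in $\{0,1,2\}$, and it equals $1$ on a set $I_k$ of exactly five indices. Since $(E_k-E_l)^2=-2$, any two of these vectors differ in exactly two entries, each by one. So the $I_k$ are distinct, and any two of them share four elements.

Such a family of sets either has four common elements, or has at least three members and lies in a set of six elements. An index outside every $I_k$ would have $\rho_i\in\{0,1\}$, so there is no such index. The two possibilities give (2) and (1), respectively.
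\end{proof}

For case (2) we need one explicit family of full fillings.

\begin{lemma}\label{lem:D4}
Let $\alpha,\gamma>0$ have rational ratio. Let $\xi$ be a class of square zero with $\xi(F)=\gamma$. Suppose that its values on the $G_i$ are four copies of $\gamma/2$, the weights of $(\alpha,\gamma)$, and any number of zeros. Then $\xi$ is nonnegative on exceptional classes.
\end{lemma}

\begin{proof}
We show by induction on the number of weights that $\xi$ is a positive multiple of a fiber class. Blow down the $G_i$ of area zero. Before the weights are subtracted, we have a class of square $\alpha\gamma$ on the five-point blowup of $\CP^2$. It is determined by its square and its values on $F$ and the $G_i$. So it equals $\frac12(\alpha F+\gamma F')$, where $F'=c_1-F$.

The class $F'$ is also a fiber class, and the components of its four singular fibers have area $\alpha/2$. So we may exchange $\alpha$ and $\gamma$, and assume $\alpha\geq\gamma$. Then the first weight is $\gamma$. Flipping its class turns this weight into zero and leaves the data for $(\alpha-\gamma,\gamma)$. When $\alpha=0$, we have $\xi=\frac\gamma2F'$.
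\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Suppose, in the tangent case, that $D$ satisfies the inequality in \eqref{eq:test}. Write $S$ for its left side. Since $\nu=1/(4A)$, we have $n^2<4A$.

\emph{Case (1) of Lemma~\ref{lem:list}.} Here $n\leq4$. We bound $S$ from below using $n^2\nu$ and the six terms with $i\leq m$.

If $n=1$, the six terms sum to at least $\frac{(A-1)^2}{4A}+\frac{6-A}4>1$. If $n=4$, then $A\geq5$ and $S\geq8/A>1$.

If $n=2$, then \eqref{eq:genus} shows that one of the six $m_i$ is not $1$. The six terms then sum to at least $(1-\frac1A)^2+\frac{A-1}{A^2}=1-\frac1A$. So $S\geq1$.

If $n=3$, the six terms sum to at least $\frac9{4A}$. So the tail contributes less than $1-\frac9{2A}\leq\frac14$, and $|m_i-3\rho_i|<\frac12$ throughout the tail. The six $m_i$ lie in $\{1,2\}$, so they contribute $12$ to the total of $14$ in \eqref{eq:genus}. Hence exactly one tail weight lies in $(\frac16,\frac56)$. But the tail weights are nonincreasing, and the first weight $\theta<1$ is followed by $\min(\theta,1-\theta)$. If $\theta$ lies in this interval, then so does the next weight. If it does not, then no weight does. This is a contradiction.

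\emph{Case (2) of Lemma~\ref{lem:list}.} If $n$ is odd, the four halves give $S\geq1$. So $n$ is even, and $n^2<4A$ gives $x=n/(2A)\leq\frac12$. If $m_i\neq0$ for one of the $A$ classes with $\rho_i=\frac1{2A}$, then
\[
S\geq Ax^2+(A-1)x^2+(1-x)^2=1+x(n-2)\geq1 .
\]
So $m_i=0$ for all these classes. Let $\xi$ be the class of Lemma~\ref{lem:D4} for $(\alpha,\gamma)=(s/\phi,1)$, with value zero on them. Apply \eqref{eq:test} to $\xi$, for which $\nu=0$. Since $\xi(D)\geq0$, the four halves and the tail together contribute at least $1$ to $S$. This is again a contradiction.
\end{proof}

\begin{example}
By Lemma~\ref{lem:D4}, the class $\frac12(AF+BF')$ on the five-point blowup of $\CP^2$ has a full filling at its accumulation point $A/B$ whenever this ratio is rational. By continuity, the same holds for every ratio. So Theorem~\ref{thm:A} applies to a whole interval of symplectic forms on one manifold.
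\end{example}

\section{Rational symplectic classes}\label{sec:classes}

In this section we combine Theorem~\ref{thm:B} with the description of the upward sweep in Proposition~\ref{prop:end}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $\omega$ is integral and that $c_M$ has an infinite staircase. Then there is a full filling at $\acc(M)$, and $\acc(M)$ is irrational by Theorem~\ref{thm:B}. Since $A+B$ is an integer, both $A$ and $B$ are irrational. A line of a basis containing $X$ would have $h=pA$, so $p=h=0$ and it would be an axis. Thus no line contains $X$, and likewise none contains $Y$. So the block in Proposition~\ref{prop:end} is the whole basis.

Suppose that case (2) of that proposition holds. Write the head of $e_j$ as $(1-\xi_j)X+\xi_jY$. Then $\ell_j(X)=-\xi_j\beta(e_j)$ and $\ell_j(Y)=(1-\xi_j)\beta(e_j)$. By Lemma~\ref{lem:collide}, each collision at the first position strictly decreases $\xi_1$, and each collision at the last position strictly increases $\xi_N$. For $t$ near $1$ we have $u(e_1)>0>u(e_N)$, so $\xi_1<\xi_N$. Hence from some time on, either $\xi_1\leq\frac12-\eta$ or $\xi_N\geq\frac12+\eta$, for a fixed $\eta>0$.

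Let $e$ be $e_1$ or $e_N$ accordingly, with head parameter $\xi$. Since $\vol\cdot pq=(h+\ell_e(X))(h+\ell_e(Y))$, inequality \eqref{eq:hodge} reads
\[
h(1-2\xi)\beta\leq\vol+\xi(1-\xi)\beta^2 .
\]
Here $\beta$ is bounded, and $h=qB-\ell_e(Y)$ tends to $+\infty$ for $e_1$ and to $-\infty$ for $e_N$. Therefore $\beta\to0$.

The point $P_0=(\vol/\per,\vol/\per)$ lies on $XY$, so $|\ell_e(P_0)|\leq\beta$. But $\ell_e(P_0)\in\frac1\per\Z$. So the head of $e$ is eventually $P_0$. This contradicts the fact that $\xi$ changes infinitely often.

Hence case (1) holds, and all lines of the basis contain a point $P=(P_x,P_y)$. By linearity, $\omega(C)=pP_x+qP_y$ for all $(C,p,q)\in\Lambda$. The vector $(0,1,-1)$ gives $P_x=P_y$, and then $\omega=P_xc_1$. So $M$ is monotone, and $\per^2/\vol=c_1^2$. As $\acc(M)$ is defined and is not $1$, we get $c_1^2\geq5$.

Conversely, the monotone manifolds with $c_1^2\geq5$ have infinite staircases \cite{MSch,CGHMP,CV}.
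\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $(b_0;b_1,\dots,b_n)$ be the weight expansion of $Q$, and put $\omega=b_0H-\sum b_iE_i$. This class is nonnegative on exceptional classes. Its square is twice the area of $Q$, and $c_1\cdot\omega$ is the affine perimeter of $Q$. By \cite{CGcc}, ellipsoid embeddings into the domain are governed by the numerical condition in (F3) for $\omega$.

The exceptional classes of area zero are pairwise orthogonal by (F1). Blowing them down changes neither this condition nor the volume and perimeter. It yields a symplectic class on a rational manifold $M$ \cite{LL}, whose embedding function is that of the domain. So the first statement follows from Theorem~\ref{thm:B}.

If $Q$ has rational vertices, then the $b_i$ are rational, and $M$ is monotone by Theorem~\ref{thm:C}. After scaling, $\omega$ is the pullback of $c_1(M)$. Then the $b_i$ are integers, so $Q$ is a lattice polygon, and twice its area equals its affine perimeter. By Pick's theorem, $Q$ has exactly one interior lattice point. So $Q$ is reflexive.
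\end{proof}

\end{document}
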